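\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathbb O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CW}{\mathcal W}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\hZ}{\widehat{\mathcal Z}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Vect}{\mathrm{Vec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
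\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exp}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title{Character D-modules and twisted quantum doubles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a theory of character D-modules on an arbitrary complex affine algebraic group $G$, which need be neither reductive nor connected. To each primitive ideal of $U(\fg)$ we attach a fusion category of Harish-Chandra bimodules and a finite L-packet of simple holonomic D-modules on $G/G_{ad}$. Under truncated convolution, the packet is the Drinfeld center of this fusion category. The packets together detect every coherent equivariant D-module. The modular categories that arise are exactly the representation categories of twisted quantum doubles of finite groups. In characteristic zero, this extends the classification of character sheaves by Lusztig and Bezrukavnikov--Finkelberg--Ostrik from reductive groups to all affine algebraic groups.
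\end{abstract}

\tableofcontents

\section{Introduction}

Fix a complex affine algebraic group $G$ of dimension $n$, and put $U=U(\fg)$. We study the categories
\be
\CD(G/G_{ad}),\qquad \CM(G/G_{ad}),\qquad \HC(G).
\ee
The first is the derived category of conjugation-equivariant D-modules, which is braided under convolution. The second is its heart, and is the Drinfeld center of the third, the category of Harish-Chandra bimodules \cite{BFO}. In \cite{Niu}, Niu described the asymptotic version of $\CD(G/G_{ad})$ by a topological quasi-triangular Hopf algebra. When $\dim G>0$ this algebra is infinite-dimensional, and one would like to break the category into pieces that are modular tensor categories. For reductive groups such pieces are given by Lusztig's families of character sheaves \cite{Lu1,BFO,Lu3}. For unipotent groups they are the L-packets of Boyarchenko and Drinfeld \cite{BD}.

In this paper we construct these pieces for every $G$ and determine which modular categories occur. The pieces are indexed by primitive ideals. Throughout, ideals of $U$ are $G$-stable, and a \emph{prime} (resp.\ \emph{primitive}) ideal means the intersection of the finitely many $G$-conjugates of a prime (resp.\ primitive) ideal in the usual sense. We write $\dim$ for Gelfand--Kirillov dimension.

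For a prime $P$, let $\CC_P$ be the category of finitely generated Harish-Chandra bimodules over $U/P$, modulo those of dimension less than $\dim U/P$. Recall that a fusion category is \emph{group-theoretical} if it is Morita equivalent to $\Vect_\Gamma^\omega$ for a finite group $\Gamma$ and a class $\omega\in H^3(\Gamma,\C^\times)$. Its center is then the category of representations of the twisted quantum double $D^\omega(\Gamma)$, a finite-dimensional quasi-triangular quasi-Hopf algebra \cite{DPR,ENO}.

\begin{Thm}\label{Thm:fusion}
For every $G$ and every primitive ideal $P$, the category $\CC_P$ is a group-theoretical fusion category. Conversely, every group-theoretical fusion category is of the form $\CC_P$, with $P$ primitive and $G$ connected.
\end{Thm}

We next pass to D-modules. The global sections of an equivariant D-module form a Harish-Chandra bimodule, usually not finitely generated.

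\begin{Def}
The \emph{L-packet} $\Pi_P$ of a primitive ideal $P$ is the set of isomorphism classes of simple $M\in\CM(G/G_{ad})$ such that $P$ is the left annihilator of a finitely generated Harish-Chandra sub-bimodule of $M$. A \emph{character D-module} is a member of some L-packet.
\end{Def}

Let $\CM_{\le d}\subset\CM(G/G_{ad})$ consist of the modules whose finitely generated sub-bimodules have dimension at most $d$, and put $\CM_d=\CM_{\le d}/\CM_{\le d-1}$. Convolution induces on $\CM_d$ a braided product, the \emph{truncated convolution}
\be
M\circledast M'=H^{d-n}(M*M'),
\ee
see Section \ref{subsec:duality}. Two primes $P,P'$ with $\dim U/P=\dim U/P'=d$ are \emph{linked} if some finitely generated Harish-Chandra $(U/P,U/P')$-bimodule has dimension $d$.

\begin{Thm}\label{Thm:packets}
Let $P$ be a primitive ideal, and let $d=\dim U/P$.
\begin{enumerate}
\item The set $\Pi_P$ is finite and non-empty, and its members are holonomic.
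\item The full subcategory $\langle\Pi_P\rangle\subset\CM_d$ of their finite direct sums is closed under $\circledast$. There are equivalences of braided monoidal categories
\be
\langle\Pi_P\rangle\simeq\CZ(\CC_P)\simeq\Rep D^\omega(\Gamma)
\ee
for some finite group $\Gamma$ and some $\omega\in H^3(\Gamma,\C^\times)$.
\item Linked primitive ideals have the same packet. The packets of unlinked primitive ideals are disjoint, and if both lie in $\CM_d$ their truncated convolution is zero.
\end{enumerate}
\end{Thm}

By Theorem \ref{Thm:fusion}, every $D^\omega(\Gamma)$ occurs. The last theorem says that there are enough character D-modules.

\begin{Thm}\label{Thm:complete}
For every non-zero coherent $L\in\CM(G/G_{ad})$ there is a character D-module $M$ with $L*M\ne0$ in $\CD(G/G_{ad})$.
\end{Thm}

Theorem \ref{Thm:fusion} is proven in Section \ref{sec:fusion}, and the other two in Section \ref{sec:packets}.

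\begin{Rem}
The category $\CC_P$ is canonical, while $(\Gamma,\omega)$ is determined only up to Morita equivalence. Our proof obtains $\Gamma$ by an induction and does not give a closed formula. We make no claim about positive characteristic, or about the untruncated convolution within a packet.
\end{Rem}

\subsection{Finite gauge theories from the character theory}

The category $\CD(G/G_{ad})$ is the value on the circle of the character field theory \cite{BGN}, and is viewed in \cite{Niu} as the category of line operators of a 3 dimensional gauge theory. One reason given there for seeking an explicit braiding is the extraction of knot invariants. Theorem \ref{Thm:packets} provides a way to do this. Each packet, with its canonical positive spherical structure, is a modular category, and so defines Reshetikhin--Turaev invariants of framed links colored by character D-modules. Its braiding is induced by the $R$-matrix of the double of $\CO_G$ that appears in \textit{op.\ cit.} The theories obtained in this way are precisely the Dijkgraaf--Witten theories.

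\subsection{Character sheaves beyond reductive groups}

The closest earlier work is \cite{BFO}. For almost simple $G$, and under a technical assumption, it identifies the character sheaves in a cell with the simple objects in the center of a cell category of Harish-Chandra bimodules. The $\ell$-adic version for connected reductive groups is due to Lusztig \cite{Lu3}; see also \cite{LY}. For semisimple $G$, the cell categories go back to Joseph, and were related to finite groups through W-algebras by Losev and Ostrik \cite{Lo,LO,Os}. In that case the first half of Theorem \ref{Thm:fusion} is essentially theirs, and we use Losev's theorem as an input.

The question of character sheaves on other groups was raised by Lusztig \cite{Lu2} and Drinfeld (see \cite{De1}). In positive characteristic it was answered for unipotent groups in \cite{BD}, which introduced L-packets as modular categories in this setting. Deshpande \cite{De2} treated groups with solvable identity component. For the jet groups of a reductive group, the generic part of the theory was constructed in \cite{BC}. Our results apply to all of these classes of groups over $\C$, without genericity assumptions.

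The arguments for reductive groups rely on the flag variety and the finiteness of the Bruhat decomposition, which have no counterpart for general $G$. For Theorem \ref{Thm:fusion} we use a monoidal form of the Mackey theory of Dixmier and Duflo \cite{Di,Du}. For Theorem \ref{Thm:packets} we compare induction functors to the two centers, as Lusztig does in \cite{Lu3}, but carry out the comparison inside bimodules. Holonomicity is usually deduced from the finiteness of the set of nilpotent orbits. We obtain it from a growth estimate instead.

\subsection{Organization and conventions}

\subsubsection*{Organization of the paper}
\begin{itemize}
\item In Section \ref{sec:cells}, we filter Harish-Chandra bimodules by dimension and construct the truncated convolution.
\item In Section \ref{sec:fusion}, we compute the categories $\CC_P$ and prove Theorem \ref{Thm:fusion}.
\item In Section \ref{sec:packets}, we identify the packets with centers and prove Theorems \ref{Thm:packets} and \ref{Thm:complete}.
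\item In Appendix \ref{app:hol}, we prove the estimate that gives holonomicity.
\end{itemize}

\subsubsection*{Conventions}

D-modules are right D-modules and are identified with their global sections. Bimodules over $U$ and their subobjects are Harish-Chandra unless stated otherwise. We write $XY=X\otimes_UY$, and reserve $\otimes$ for the tensor product over $\C$. The symbols $\Hom_{A-}$ and $\Hom_{-A}$ refer to left and right modules. The dimension of a vector space is written $\dim_\C$.

If $P$ is prime, then $A=U/P$ has a semisimple Artinian ring of fractions $\Frac A$. We use the following standard facts.
\begin{enumerate}
\item[(F1)] A finitely generated $A$-module is torsion if and only if its dimension is less than $\dim A$ \cite{KL}.
\item[(F2)] The prime $P$ is primitive if and only if the field $Z(\Frac A)^G$ is $\C$. This is the Dixmier--Moeglin equivalence \cite{Di,Mo}.
\item[(F3)] The algebra $U$ has global dimension $n$. For a finitely generated module $X$, the module $\Ext^i_U(X,U)$ vanishes for $i<n-\dim X$, and has dimension at most $n-i$ for all $i$ \cite[Appendix IV]{Bj}.
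\end{enumerate}

\section{Cell categories attached to algebraic groups}\label{sec:cells}

\subsection{D-modules and Harish-Chandra bimodules}

A Harish-Chandra bimodule is a $U$-bimodule with a compatible algebraic action of $G$, whose derivative is $\ad(x)m=xm-mx$. It is the same thing as a $G$-equivariant left, or right, $U$-module. Let $\CF\subset\HC(G)$ be the full subcategory of \emph{free} bimodules $V\otimes U$, where $V$ is a finite-dimensional representation of $G$. It is a rigid monoidal category, with duals $F^\vee=\Hom_{-U}(F,U)$ and $F^*=\Hom_{U-}(F,U)$.

Every finitely generated bimodule has a free resolution. If it is killed by $P$ on the right, it also has a resolution by bimodules $V\otimes U/P$. Hence $\Tor$ and one-sided $\Ext$, over $U$ or $U/P$, take finitely generated Harish-Chandra bimodules to finitely generated Harish-Chandra bimodules.

For an $\CF$-bimodule category $\mathcal X$, let $\CZ_\CF(\mathcal X)$ be the category of objects $M$ with a \emph{half-braiding}. This is a natural, unital and multiplicative family of maps $\beta_F:MF\to FM$, for $F\in\CF$. These maps are invertible by rigidity. We recall the following observation of \cite{BFO}, with a proof that applies to every $G$.

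\begin{Lem}\label{Lem:center}
There is an equivalence $\CM(G/G_{ad})\simeq\CZ_\CF(\HC(G))$. Under it, $H^{-i}(M*M')$ is $\Tor_i^U(M,M')$ with the composite half-braiding.
\end{Lem}

\begin{proof}
For $F=V\otimes U$ we have $MF=M\otimes V$ and $FM=V\otimes M$. A family of linear maps between these spaces that is natural in $V$ has the form
\be\label{eq:halfbraiding}
\beta(m\otimes v_j)=\sum_i v_i\otimes\rho_{ij}m
\ee
for a unique map $\CO_G\otimes M\to M$, where $\rho_{ij}$ are the matrix coefficients of $V$. The family is unital and multiplicative exactly when this map is a module structure. It consists of bimodule maps exactly when the module structure is equivariant and satisfies the Leibniz rule for the left action of $\fg$. Thus we obtain weakly equivariant D-modules.

By symmetrization, the remaining morphisms of $\CF$ are generated by the multiplication $\fg\otimes U\to U$. For a basis $x_i$ of $\fg$, naturality with respect to this morphism reads
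\be\label{eq:leftright}
mx_j=\sum_i x_i(\mathrm{Ad}_{ij}\,m).
\ee
This is the relation between left- and right-invariant vector fields. It says that $\ad(x)$ is given by the adjoint vector field, which is strong equivariance. Finally, the relative de Rham complex of the multiplication $G\times G\to G$ is the Chevalley--Eilenberg complex computing $M\otimes^L_UM'$, and $\CO_G$ acts on it through the coproduct.
\end{proof}

\subsection{The filtration by dimension}

Let $X$ be a bimodule generated by a finite-dimensional $G$-stable subspace $X_0$. Since $U_{\le k}X_0=X_0U_{\le k}$, its dimension, multiplicity and associated variety are the same on both sides. If $J$ is its left annihilator, then $U/J$ embeds as a left module in a finite sum of copies of $X$. So $X$ and $U/J$ have the same dimension and associated variety, and likewise on the right. In particular, the dimension of a $\Tor$ or $\Ext$ is at most that of either argument.

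Fix $d$. A bimodule is \emph{negligible} if its finitely generated sub-bimodules have dimension less than $d$. Let $\CB$ be the category of finitely generated bimodules of dimension at most $d$, modulo the negligible ones. The multiplicity in dimension $d$, denoted by $\mult$, is additive, so objects of $\CB$ have finite length. The tensor product descends to a right exact product on $\CB$, and $\CF$ acts on both sides by exact functors.

A finitely generated $X$ is \emph{critical} if it is simple in $\CB$ and has no non-zero negligible sub-bimodule. Every finitely generated bimodule of dimension at most $d$ has a finite filtration with critical or negligible factors. The two annihilators of a critical $X$ are prime. Indeed, if $IJX=0$ and $JX\ne0$, then $IX$ is a quotient of the negligible bimodule $I\otimes_U(X/JX)$, so $IX=0$. By (F1), $X$ is torsion-free over the quotient of $U$ by either annihilator.

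Let $P$ be prime, with $A=U/P$ of dimension $d$. Let $\CN_P$ and ${}_P\CN$ be the full subcategories of $\CB$ of objects killed by $P$ on the right and on the left, respectively. Their intersection is $\CC_P$. For $N\in\CN_P$ put $N^\vee=\Hom_{-A}(N,A)$.

\begin{Lem}\label{Lem:exact}
\begin{enumerate}
\item The product $\CN_P\times{}_P\CN\to\CB$ is exact in each variable.
\item The functor $N\mapsto N^\vee$ is an anti-equivalence $\CN_P\to{}_P\CN$. For $Y\in\CB$ and $N,N_1\in\CN_P$,
\be\label{eq:adjunction}
\Hom_\CB(YN,N_1)=\Hom_\CB(Y,N_1N^\vee).
\ee
\item If $N\in\CN_P$ and $N'\in{}_P\CN$ are non-zero, then $NN'\ne0$.
\item The category $\CC_P$ is rigid, its unit $A$ is simple, and $\End_\CB(A)=Z(\Frac A)^G$. If $P$ is primitive, then $\CN_P$ and ${}_P\CN$ have finite-dimensional morphism spaces.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $N$ be a critical bimodule in $\CN_P$, and let $A'$ be the quotient of $U$ by its left annihilator. Regular elements of $A'$ act injectively on $N\otimes_A\Frac A$. This right module has finite length over $\Frac A$, so they act bijectively. By symmetry,
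\be
\Frac A'\otimes_{A'}N\cong N\otimes_A\Frac A.
\ee
The right side is flat and injective over $A$. Thus $\Tor_1^A(N,N')$ and $\Ext^1_{-A}(N_1,N)$ vanish after left localization to $\Frac A'$, and are negligible by (F1). By d\'evissage, the same is true for every $N$. This proves (1), and shows that $\Hom_{-A}$ is exact in both variables on $\CN_P$.

The map $N_1N^\vee\to\Hom_{-A}(N,N_1)$ and the biduality map are isomorphisms for $N=V\otimes A$. By exactness they are isomorphisms for all $N$. The same holds with the sides exchanged, which gives (2) and the rigidity of $\CC_P$.

The object $A$ is simple by (F1). Its endomorphisms are represented by equivariant bimodule maps from non-zero ideals of $A$ to $A$, that is, by elements of $Z(\Frac A)^G$. If $N\ne0$, the evaluation $N^\vee N\to A$ is non-zero by (2), and hence surjective. So $N^\vee NN'$ surjects onto $N'$, proving (3).

If $P$ is primitive, then $\End_\CB(A)=\C$, and $\Hom_\CB(V\otimes A,N)=\Hom_\CB(A,V^*\otimes N)$ is finite-dimensional. Every object of $\CN_P$ is a quotient of some $V\otimes A$, and (4) follows.
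\end{proof}

Parts (2) and (3) show that being linked is an equivalence relation.

\subsection{Duality and truncated convolution}\label{subsec:duality}

Extend the product on $\CB$ to the category $\Pro\CB$ of pro-objects, so that it commutes with cofiltered limits. Consider the abelian category
\be
\hZ=\CZ_\CF(\Pro\CB).
\ee
Every finitely generated bimodule has a free presentation, so a natural transformation between right exact functors extends uniquely from $\CF$ to all such bimodules. Thus the half-braiding of $K\in\hZ$ extends to natural multiplicative isomorphisms $\beta_Y:KY\to YK$ for $Y\in\CB$, and then for $Y\in\Pro\CB$. As for any Drinfeld center, $\hZ$ acquires an associative braided product. We will not need a unit for it.

By \eqref{eq:halfbraiding}, the largest negligible sub-bimodule of an equivariant D-module is a D-submodule. Hence a simple $M\in\CM(G/G_{ad})$ defines a simple object of $\CM_d$ for exactly one $d$. All its non-zero finitely generated sub-bimodules then have dimension $d$, and $M$ is determined by its image in $\CM_d$.

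\begin{Prop}\label{Prop:duality}
Put $c=n-d$. The functor $\DD X=\Ext^c_{U-}(X,U)$ is an anti-equivalence of $\CB$ which takes $\CN_P$ onto ${}_P\CN$. It induces an anti-equivalence $\DD:\hZ\to\CM_d$. On $\Ind\CB$ the functors $\Tor_i^U$ vanish for $i>c$, and for $K,K'\in\Pro\CB$ we have
\be\label{eq:dualtensor}
\DD(K'K)\cong\Tor^U_c(\DD K,\DD K').
\ee
For $K,K'\in\hZ$ this is an isomorphism $\DD(K'K)\cong\DD K\circledast\DD K'$ in $\CM_d$.
\end{Prop}

\begin{proof}
By (F3), $\RHom_{U-}(X,U)$ is $\DD X[-c]$ modulo negligible cohomology. So $\DD$ is exact on $\CB$, and by biduality it has the inverse $\Ext^c_{-U}(-,U)$. The left action on $\DD X$ comes from the right action on $X$, and the reverse holds for $\DD^{-1}$. This gives the statement about $\CN_P$.

There are natural multiplicative isomorphisms $\DD(FXF')\cong F'^*(\DD X)F^*$. Therefore $\DD$ identifies $\hZ^{op}$ with $\CZ_\CF(\Ind\CB)$. Now $\Ind\CB$ is the Serre quotient of the category of all bimodules that are locally of dimension at most $d$. The quotient functor commutes with the two actions of $\CF$. By rigidity, so does its fully faithful right adjoint. Both functors lift to centers, and Lemma \ref{Lem:center} gives $\CZ_\CF(\Ind\CB)\simeq\CM_d$.

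Let $F_\bullet\to Y$ be a free resolution, with $Y\in\CB$. Modulo negligible bimodules, the complex $(\DD K)F_\bullet^*$ computes $\DD K\otimes_U^L\DD Y[-c]$. It lies in non-negative degrees, which proves the vanishing. Moreover,
\be\label{eq:kernel}
\Tor^U_c(\DD K,\DD Y)=\ker\big((\DD K)F_0^*\to(\DD K)F_1^*\big)=\DD(YK).
\ee
Passing to limits in $Y$ gives \eqref{eq:dualtensor}. The isomorphism is compatible with inserting a free bimodule on the left, in the middle or on the right, and hence with half-braidings.
\end{proof}

We equip $\circledast$ with the associativity constraint and braiding transported from $\hZ$. Explicitly, \eqref{eq:kernel} presents $M\circledast M'$ as a colimit of subobjects of objects $MF$, and the braiding is the restriction of \eqref{eq:halfbraiding}.

\section{Fusion categories from primitive ideals}\label{sec:fusion}

In this section we prove Theorem \ref{Thm:fusion}. We start with reductive groups. These must be allowed to be disconnected, since they will arise as stabilizers.

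Call an exact monoidal functor an \emph{embedding} if it induces a bijection on the subobjects of each object. Looking at graphs of morphisms, one sees that this is the same as being fully faithful with image closed under subquotients. A rigid abelian monoidal category that embeds in a group-theoretical fusion category is itself a group-theoretical fusion category \cite[Proposition 8.44]{ENO}.

\subsection{Reductive groups}

\begin{Lem}\label{Lem:model}
Let an algebraic group $Q$ act on a finite-dimensional semisimple algebra $B$, transitively on its simple factors. Suppose that the derivative of the action is given by commutators with an equivariant map $\fq\to B$. Let $\CE(B,Q)$ be the category of finite-dimensional $Q$-equivariant $B$-bimodules on which $\fq$ acts by commutators. Then $\CE(B,Q)$ is a group-theoretical fusion category.
\end{Lem}

\begin{proof}
Write $B=\prod_y\End(V_y)$. The category $\CE^\circ=\CE(B,Q^\circ)$ is a full subcategory of $B$-bimodules, closed under summands, products and duals. It is thus a multi-fusion category, and its simple objects are the $\Hom(V_{y'},V_y)$ with $y\sim y'$, for an equivalence relation $\sim$.

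The group $Q$ acts on $\CE^\circ$ by twisting. The given actions of $Q^\circ$ trivialize this on $Q^\circ$, so $\pi=Q/Q^\circ$ acts, and $\CE(B,Q)$ is the equivariantization. As in \cite{Nik}, it is the category of module endofunctors of $\CE^\circ$ over the crossed product $\CE^\circ\rtimes\pi$. Indeed, such a functor is right multiplication by an object with a $\pi$-equivariant structure.

By transitivity the crossed product is an indecomposable multi-fusion category, so it is Morita equivalent to its corner at any $y$. The simple objects of this corner are $\Hom(V_{gy},V_y)\boxtimes g$ with $gy\sim y$, and they are invertible. Hence the corner is some $\Vect^\omega_\Gamma$. Finally, the unit $B$ of $\CE(B,Q)$ is simple.
\end{proof}

We recall Losev's theorem. Let $S$ be a simply connected semisimple group. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\fs$, and let $\OO$ be the orbit of $e$. Grade $\fs$ by $\ad h$, and let $\chi$ be the Killing pairing with $e$. Put
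\be\label{eq:dagger}
\fm_\chi=\{x-\chi(x):x\in\fs_{\le-2}\},\qquad X_\dagger=(X/X\fm_\chi)^{\ad\fs_{\le-1}},\qquad \CW=U(\fs)_\dagger.
\ee

\begin{Thm}[{\cite[Theorem 1.3.1 and Section 3.5]{Lo}, \cite{Gi2}}]\label{Thm:Losev}
Consider finitely generated Harish-Chandra bimodules for $S$ with associated variety in $\overline\OO$, modulo those with associated variety in $\partial\OO$. The functor $X\mapsto X_\dagger$, with the natural maps $X_\dagger\otimes_\CW Y_\dagger\to(XY)_\dagger$, embeds this category in the category of finite-dimensional $Z_S(e,h,f)$-equivariant $\CW$-bimodules. The Lie algebra of $Z_S(e,h,f)$ acts on $X_\dagger$ by commutators with its image in $\CW$.
\end{Thm}

\begin{Prop}\label{Prop:reductive}
If $G^\circ$ is reductive and $P$ is primitive, then $\CC_P$ is a group-theoretical fusion category.
\end{Prop}

\begin{proof}
Write $\fg=\fz\oplus\fs$, with $\fz$ the center and $\fs$ semisimple. The algebra $U(\fz)$ has finite-dimensional image in $A=U/P$. So objects of $\CC_P$ are finitely generated over $U(\fs)$.

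Let $P_i$ be the ordinary primes minimal over $P$. The associated variety of $U/P_i$ is the closure of a nilpotent orbit \cite{Jo}. Fix one such orbit $\OO$, with stabilizer $G'\subset G$, and let $P'$ be the intersection of the $P_i$ attached to $\OO$. Modulo negligible bimodules for $G^\circ$ we have $A=\bigoplus U/P_i$. Thus each $X\in\CC_P$ splits into $(U/P_i,U/P_j)$-components, which vanish unless $P_i$ and $P_j$ have the same orbit. So $X$ is canonically a direct sum indexed by the conjugates of $\OO$, and $G$ permutes the summands. Taking the summand for $\OO$ embeds $\CC_P$ in the category $\CC_{P'}$ for $G'$. We may therefore assume that $G$ preserves $\OO$.

Put $Q=Z_G(e,h,f)$. By the conjugacy of $\mathfrak{sl}_2$-triples, $G$ is generated by $Q$ and the image of $S$. Formula \eqref{eq:dagger} shows that $Q$ acts on each $X_\dagger$, compatibly with products. The algebra $B=A_\dagger$ is a finite-dimensional quotient of $U(\fz)\otimes\CW$, and $\fq$ acts on every $X_\dagger$ by commutators with a map $\fq\to B$. After averaging over $Q/Q^\circ$, this map is equivariant. We obtain an exact monoidal functor from $\CC_P$ to $Q$-equivariant $B$-bimodules.

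Call a $U(\fs)$-sub-bimodule $X'\subset X$ saturated if $X/X'$ has no non-zero negligible sub-bimodule. By Theorem \ref{Thm:Losev}, saturated sub-bimodules correspond bijectively to $Z_S(e,h,f)$-stable $\CW$-sub-bimodules of $X_\dagger$. The subobjects of $X$ in $\CC_P$ are the saturated ones that are stable under $Q$ and multiplication by $\fz$. They correspond to the $Q$-stable $B$-sub-bimodules of $X_\dagger$. So our functor is an embedding.

Taking $X=A$, we see that $B$ has no non-zero proper $Q$-stable ideal. Hence $B$ is semisimple and $Q$ is transitive on its factors. Lemma \ref{Lem:model} now applies.
\end{proof}

\subsection{Removing the unipotent radical}

We use the algebraic form of Kashiwara's lemma. Let $v_1,\dots,v_r$ be commuting locally nilpotent operators on a vector space $T$, and let $\partial_1,\dots,\partial_r$ be operators with $[v_i,\partial_j]=\delta_{ij}$. Then
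\be\label{eq:Kashiwara}
T=\bigoplus_{\alpha}\partial_1^{\alpha_1}\cdots\partial_r^{\alpha_r}T_0,\qquad T_0=\bigcap_i\ker v_i,
\ee
and each monomial is injective on $T_0$. This follows by applying the case $r=1$ repeatedly. The $\partial_j$ need not commute.

Let $V\subset G$ be a normal vector subgroup. We view $S(\fv)\subset U$ as the functions on $\fv^*$. Note that $IU=UI$ for every $G$-stable ideal $I\subset S(\fv)$.

\begin{Lem}\label{Lem:orbit}
If $P$ is primitive, then $P\cap S(\fv)$ is the ideal of the closure of a $G$-orbit in $\fv^*$.
\end{Lem}

\begin{proof}
Let $A_0$ be the image of $S(\fv)$ in $A$. Non-zero $G$-stable ideals of $A_0$ have non-zero product. So $A_0$ is reduced, and $G$ permutes the components of its spectrum transitively.

The left $A_0$-torsion of $A$ is a $G$-stable right ideal, hence an ideal. It is generated by a finite-dimensional $G$-stable subspace, and so is killed by a non-zero $G$-stable ideal of $A_0$. It therefore vanishes, as does the right torsion. Thus $\Frac A_0\subset\Frac A$. An invariant element of $\Frac A_0$ commutes with $\fg$, and is constant by (F2). By Rosenlicht's theorem, $\mathrm{Spec}\,A_0$ has a dense orbit.
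\end{proof}

Fix $\ell\in\fv^*$, with orbit $\Omega$, stabilizer $H$ and maximal ideal $\fm\subset S(\fv)$. Let $I$ be the ideal of $\overline\Omega$.

\begin{Prop}\label{Prop:Mackey}
There is a bijection $P\leftrightarrow P'$ between primes of $U$ with $P\cap S(\fv)=I$ and primes of $U(\fh)$, for the group $H$, that contain $\fm$. It comes with monoidal equivalences $\CC_P\simeq\CC_{P'}$. In particular, $P$ is primitive if and only if $P'$ is.
\end{Prop}

\begin{proof}
Put $U_\Omega=U/IU$ and $U_\ell=U(\fh)/\fm U(\fh)$. We first compare all bimodules over these algebras, finitely generated or not.

Through its left action, a $U_\Omega$-bimodule $X$ is an equivariant quasi-coherent sheaf on $\overline\Omega$. So $X\mapsto X/\fm X$ is exact, and kills exactly the bimodules supported on $\partial\Omega$. Its values are $H$-equivariant right $U_\Omega$-modules $T$ satisfying
\be\label{eq:fiber}
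tv=\ell(v)t-v\cdot t,\qquad t\in T,\ v\in\fv,
\ee
where $v\cdot t$ is the derivative of the group action. Conversely, given such a $T$, the induced representation $\Ind_H^GT$ is an equivariant right $U_\Omega$-module, hence a bimodule. By \eqref{eq:fiber}, the left action of $S(\fv)$ on it is multiplication by functions on $\Omega=G/H$. Since $\Omega$ is open in the affine variety $\overline\Omega$, its fiber at $\ell$ is $T$. Thus these modules $T$ form the quotient of the category of $U_\Omega$-bimodules by those supported on $\partial\Omega$.

By \eqref{eq:fiber}, $\fm$ acts locally nilpotently on $T$, so the local ring $\CO_{\Omega,\ell}$ acts. Choose a basis $x_j$ of a complement to $\fh$ in $\fg$, and dual local coordinates $v_i\in\fm$ on $\Omega$. Correcting the $x_j$ by a matrix over $\CO_{\Omega,\ell}$ that is congruent to the identity, we obtain operators $\partial_j$ as in \eqref{eq:Kashiwara}. Filter $T$ by the kernels of the powers of $\fm$. Monomials in the $x_j$ and in the $\partial_j$ have the same leading terms for this filtration. The PBW theorem then gives
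\be
T^\fm\otimes_{U(\fh)}U\cong T,
\ee
where $T^\fm$ is the subspace killed by $\fm$. It is an $H$-equivariant right $U_\ell$-module on which $V$ acts trivially, that is, a Harish-Chandra $U_\ell$-bimodule. Conversely, for any such bimodule $Y$, the module $Y\otimes_{U(\fh)}U$ satisfies \eqref{eq:fiber}. Its subspace killed by $\fm$ is $Y$, because $U$ is free over $U(\fh)$.

Therefore $r(X)=(X/\fm X)^\fm$ is an equivalence from $U_\Omega$-bimodules, modulo those supported on $\partial\Omega$, to $U_\ell$-bimodules. It is monoidal, since
\be
r(X)\otimes_{U(\fh)}r(Y)\otimes_{U(\fh)}U
=r(X)\otimes_{U(\fh)}Y
=(X/\fm X)\otimes_UY
=r(XY)\otimes_{U(\fh)}U.
\ee

Ideals of $U_\ell$ now correspond to ideals $J$ of $U_\Omega$ such that $U_\Omega/J$ has no sections supported on $\partial\Omega$. Since $r$ respects products of ideals, primes correspond to primes. A prime containing $I$ satisfies this condition exactly when it meets $S(\fv)$ in $I$. This is the required bijection.

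The functor $r$ takes finitely generated $U/P$-bimodules to finitely generated $U(\fh)/P'$-bimodules, these being the noetherian objects, and each of the latter arises in this way. A finitely generated bimodule is negligible exactly when it is killed by an ideal strictly larger than the prime. This includes those supported on $\partial\Omega$, and $r$ preserves and reflects the property. Hence $\CC_P\simeq\CC_{P'}$. The last assertion follows from (F2) and Lemma \ref{Lem:exact}(4).
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{Thm:fusion}]
We use induction on $\dim G$, and then on the number of components. By Lemma \ref{Lem:orbit} and Proposition \ref{Prop:Mackey}, we may assume that for every normal vector subgroup $V$, the algebra $\fv$ maps to $A$ through a $G$-fixed character $\ell$. The normal subgroup $\exp(\ker\ell)$ acts trivially on all $A$-bimodules, and we may divide by it. So we may also assume that $\ell$ is always injective. In particular $\dim V\le1$.

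Let $\fu$ be the Lie algebra of the unipotent radical. If $\fu=0$, we apply Proposition \ref{Prop:reductive}. Otherwise its center is spanned by a $G$-fixed element $z$ with $z-1\in P$. If $\fu$ had nilpotency class at least $3$, the penultimate non-zero term of its lower central series would be abelian of dimension at least $2$. Hence $\fu$ is a Heisenberg algebra.

Choose a Levi subgroup $L\subset G$, and an $L$-stable decomposition $\fu=\mathfrak e\oplus\C z$, with $\mathfrak e$ symplectic and possibly zero. Let $\mathbb A=U(\fu)/(z-1)$ be the Weyl algebra, and let $\nu:\fl\to\mathfrak{sp}(\mathfrak e)\subset\mathbb A$ be the natural map. The elements $x-\nu(x)$ commute with $\mathbb A$, and give an isomorphism
\be
U/(z-1)\cong\mathbb A\otimes U(\fl).
\ee
For a bimodule $X$ over this algebra, apply \eqref{eq:Kashiwara} to the adjoint and the left actions of $\mathfrak e$. We find $X=\mathbb A\otimes X^{\ad\mathfrak e}$, where the second factor is a Harish-Chandra bimodule for $L$. Thus $Y\mapsto\mathbb A\otimes Y$ is a monoidal equivalence from $\HC(L)$ to $U/(z-1)$-bimodules. It identifies $\CC_P$ with the category of a primitive ideal for $L$, and Proposition \ref{Prop:reductive} finishes the proof.
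\end{proof}

\begin{Exp}
If $G$ is connected and solvable, the induction ends at a subgroup $L$ of a torus. Then $\CC_P\simeq\Rep(L/L^\circ)$, so only untwisted doubles of abelian groups occur.
\end{Exp}

\subsection{Realizing a given fusion category}

\begin{proof}[Proof of the second part of Theorem \ref{Thm:fusion}]
Let $\CC$ be the category of module endofunctors of an indecomposable semisimple module category over $\Vect^\omega_\Gamma$. Let $Y$ be the $\Gamma$-set of simple objects of the module category. Its associativity constraint is a cochain $\alpha\in C^2(\Gamma,(\C^\times)^Y)$, whose coboundary is $\omega^{\pm1}$ and so takes values in the constant functions. After possibly inverting $\alpha$, an object of $\CC$ is a finite-dimensional space $X=\bigoplus_{x,y\in Y}X_{x,y}$ with isomorphisms $s_g:X_{x,y}\to X_{gx,gy}$ such that
\be\label{eq:twisted}
s_gs_h=\frac{\alpha(g,h)_{ghx}}{\alpha(g,h)_{ghy}}\,s_{gh}\qquad\text{on }X_{x,y}.
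\ee
The product is the tensor product over $\C^Y$.

Let $T=(\C^\times)^Y/\C^\times$. The image of $\alpha$ in $C^2(\Gamma,T)$ is a cocycle, and defines an extension $H$ of $\Gamma$ by $T$. Let $\epsilon_y$ be the coordinates on $\C^Y$. The points
\be
\lambda_y=\epsilon_y-\frac1{|Y|}\sum_{x\in Y}\epsilon_x\in\mathfrak t^*
\ee
are distinct and form one $H$-orbit. Their ideal $P_H$ is primitive, with quotient $\C^Y$. A Harish-Chandra bimodule over this quotient is an $H$-equivariant space $\bigoplus X_{x,y}$ on which $t\in T$ acts by $t_x/t_y$ on $X_{x,y}$. This is exactly \eqref{eq:twisted}, so $\CC_{P_H}\simeq\CC$.

Embed $H$ in some $GL_m$. Since $H$ is reductive, $GL_m/H$ is affine. So $H$ is the stabilizer of a vector $\ell$ in a representation $\fv^*$ of $GL_m$. The group $G=GL_m\ltimes\fv$ is connected, and the stabilizer of $\ell$ in it is $H\ltimes\fv$. Harish-Chandra $U_\ell$-bimodules for this stabilizer are just Harish-Chandra bimodules for $H$. Proposition \ref{Prop:Mackey} gives a primitive ideal $P$ for $G$ with $\CC_P\simeq\CC$.
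\end{proof}

\section{L-packets and quantum doubles}\label{sec:packets}

In this section we prove Theorems \ref{Thm:packets} and \ref{Thm:complete}. By Proposition \ref{Prop:duality} we may work in $\hZ$, where the product is the ordinary tensor product of bimodules.

\subsection{The fiber at a prime ideal}

Let $P$ be prime, with $A=U/P$ of dimension $d$. For $K\in\hZ$, the isomorphism $\beta_A:KA\to AK$ commutes with the two projections from $K$. Hence
\be
\Phi_P(K):=KA=AKA
\ee
is the largest quotient of $K$ that lies in $\Pro\CC_P$. For $Y\in\CC_P$, the maps $\beta_Y$ give it a half-braiding. We have $\Phi_P(KK')=K\Phi_P(K')=\Phi_P(K)\Phi_P(K')$, and this identification respects associativity. It respects braidings by the naturality of $\beta$. Thus $\Phi_P$ is a right exact braided functor from $\hZ$ to the center of $\Pro\CC_P$.

\begin{Lem}\label{Lem:linked}
If $P$ and $P'$ are linked, then $\Phi_P(K)\ne0$ if and only if $\Phi_{P'}(K)\ne0$.
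\end{Lem}

\begin{proof}
Choose a non-zero $Y\in{}_P\CN\cap\CN_{P'}$. Then $\Phi_P(K)Y=KY\cong YK=Y\Phi_{P'}(K)$. A non-zero pro-object has a simple quotient, so Lemma \ref{Lem:exact}(3) applies.
\end{proof}

From now on $P$ is primitive, and we drop it from the notation $\Phi_P,\CN_P,\CC_P$. By the standard construction of the central comonad \cite{DS,BV}, the forgetful functor $\hZ\to\Pro\CB$ has a right adjoint $R$. Likewise $\CZ(\CC)\to\CC$ has a right adjoint $R_\CC$, and this adjunction extends to pro-objects. They are given by
\be
R(X)=\int_{F\in\CF}FXF^\vee,\qquad R_\CC(X)=\bigoplus_{Y\in\mathrm{Irr}\,\CC}YXY^\vee.
\ee
Here we use Theorem \ref{Thm:fusion}. For $X\in\CC$, the counit $\varepsilon:R(X)\to X$ factors through $\Phi R(X)$. It therefore induces a central morphism $\Phi R(X)\to R_\CC(X)$. The following is the main calculation of this section.

\begin{Prop}\label{Prop:key}
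Let $X\in\CC$.
\begin{enumerate}
\item The morphism $\Phi R(X)\to R_\CC(X)$ is an isomorphism.
\item If $K\in\hZ$ and $\Phi(K)\in\CC$, then $R(X)K\cong R(X\Phi(K))$ in $\hZ$.
\end{enumerate}
\end{Prop}

\begin{proof}
We first rewrite $R(X)$ as an end over $\CN$. By \eqref{eq:adjunction}, a wedge $K'\to NXN^\vee$, for $N\in\CN$, is the same as a natural transformation $K'N\to NX$ of right exact functors of $N$. The maps
\be
R(X)N\xrightarrow{\ \beta_N\ }NR(X)\xrightarrow{\ \varepsilon\ }NX
\ee
give such a wedge $\pi_N:R(X)\to NXN^\vee$. For $N=FA$ it is the projection to $FXF^\vee$. Every object of $\CN$ is a quotient of some $FA$, so a wedge is determined by these components. It follows that $\pi$ is universal:
\be
R(X)=\int_{N\in\CN}NXN^\vee.
\ee
The morphism in (1) has components $\pi_Y$, for $Y\in\mathrm{Irr}\,\CC$.

By Lemma \ref{Lem:exact}(4), $\CN$ is a locally finite abelian category over $\C$. It is therefore a directed union of finite abelian subcategories $\CN_i$ that are closed under subquotients \cite[Section 1.9]{EGNO}. Since $\CC$ is fusion, we may assume that they all contain $\CC$. Identify $\CN_i$ with the finite-dimensional modules over a finite-dimensional algebra $E_i$.

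The functor $(N,N_1)\mapsto NXN_1^\vee$ is exact in both variables. By the universal property of the Deligne product \cite[Section 1.11]{EGNO}, it extends to an exact functor $m_X$ from finite-dimensional $E_i$-bimodules to $\CB$, with
\be
m_X(\Hom_\C(N_1,N))=NXN_1^\vee.
\ee
A natural transformation of right exact functors on $\CN_i$ is the same as its value on the regular module $E_i$, which must commute with the endomorphisms of that module. So the end over $\CN_i$ is a finite limit, and $m_X$ preserves it. The commutant of the right multiplications in $\End_\C(E_i)$ is $E_i$ (compare \cite{FSS}). Therefore
\be\label{eq:limit}
R(X)=\varprojlim_i m_X(E_i),
\ee
and $\pi_N$ is induced by the action map $E_i\to\End_\C(N)$.

The subcategory $\CC\subset\CN_i$ is closed under subquotients. So it consists of the modules over a quotient $E_i/J$, which is semisimple. The object $AN$ is the largest quotient of $N$ in $\CC$, namely $N/JN$. Similarly, $N_1^\vee A$ is the dual of the largest subobject of $N_1$ in $\CC$. Thus the natural map
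\be
A\,m_X(T)\,A\longrightarrow m_X\big(T/(JT+TJ)\big)
\ee
is an isomorphism for $T=\Hom_\C(N_1,N)$. These $T$ include the free $E_i$-bimodules, and both sides are right exact, so it is an isomorphism for every $T$. Taking $T=E_i$ gives
\be
A\,m_X(E_i)\,A=m_X(E_i/J)=\bigoplus_{Y\in\mathrm{Irr}\,\CC}YXY^\vee.
\ee
Passing to the limit in \eqref{eq:limit} proves (1).

For (2), the half-braiding of $K$ gives natural isomorphisms $NXN_1^\vee K\cong NX\Phi(K)N_1^\vee$. By right exactness they extend to $m_X(T)K\cong m_{X\Phi(K)}(T)$ for all $T$. Then \eqref{eq:limit} gives an isomorphism $R(X)K\cong R(X\Phi(K))$ in $\Pro\CB$. Its component at $N$ is adjoint to the composite
\be
R(X)KN\to R(X)NK\to NR(X)K\to NXK,
\ee
by the naturality of $\beta$ for the evaluation $N^\vee N\to A$. These are also the components of the morphism in $\hZ$ adjoint to $\varepsilon\otimes1:R(X)K\to XK$. So the two morphisms agree, and (2) follows.
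\end{proof}

\subsection{Identifying the centers}

Let $\CP\subset\hZ$ be the full subcategory of direct summands of the objects $R(X)$, for $X\in\CC$.

\begin{Prop}\label{Prop:center}
The category $\CP$ is closed under products, and $\Phi:\CP\to\CZ(\CC)$ is a braided equivalence. Objects of $\CP$ are semisimple in $\hZ$. A simple $K\in\hZ$ belongs to $\CP$ if and only if $\Phi(K)\ne0$. For such $K$, one has $\Phi_{P'}(K)\ne0$ exactly when $P'$ is linked to $P$.
\end{Prop}

\begin{proof}
For $K\in\hZ$ and $X\in\CC$, Proposition \ref{Prop:key}(1) gives
\be\label{eq:ff}
\Hom_{\hZ}(K,R(X))=\Hom(K,X)=\Hom(\Phi K,X)=\Hom_{\CZ}(\Phi K,\Phi R(X)),
\ee
and the composite is the map induced by $\Phi$. So $\Phi$ is bijective on morphisms with target in $\CP$. The category $\CZ(\CC)$ is fusion \cite{ENO}, and each of its objects is a summand of some $R_\CC(X)$. Hence $\Phi:\CP\to\CZ(\CC)$ is an equivalence. By Proposition \ref{Prop:key}(2), $\CP$ is closed under products, and we have seen that $\Phi$ is braided.

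Let $K$ be a non-zero subquotient of $R(X)$ in $\hZ$. Let $S\in\CB$ be a simple quotient of $K$, with right annihilator $P'$. Since $R(X)\subset\prod_FFXF^\vee$, the object $S$ is a subquotient of some $FXF^\vee$. It is then a subquotient of $FY$ for a composition factor $Y$ of $XF^\vee$. The annihilators of $Y$ are $P$ on the left and $P'$ on the right. Thus $\Phi_{P'}(K)\ne0$ for some $P'$, and every such $P'$ is linked to $P$. By Lemma \ref{Lem:linked}, $\Phi_{P'}(K)\ne0$ exactly for the $P'$ linked to $P$. In particular $\Phi(K)\ne0$.

Now let $K\in\CP$ have simple image in $\CZ(\CC)$, and let $K'\subsetneq K$ be a subobject in $\hZ$. We have just shown that $\Phi(K/K')\ne0$. By right exactness, $\Phi K'\to\Phi K$ is zero, so $K'=0$ by \eqref{eq:ff}. Hence $K$ is simple in $\hZ$, and all objects of $\CP$ are semisimple.

Finally, a simple $K$ with $\Phi(K)\ne0$ has a non-zero map to some $X\in\CC$. It therefore embeds in $R(X)$, and belongs to $\CP$.
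\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:packets}]
Let $M$ be a simple equivariant D-module whose image in $\CM_d$ is a non-zero object $\DD K$. Then $M\in\Pi_P$ if and only if $\DD K$ has a non-zero subobject in ${}_P\CN$. By Proposition \ref{Prop:duality}, this means that $K$ has a non-zero quotient in $\CN_P$, that is, $\Phi(K)\ne0$. So $\Pi_P$ injects into the set of simple objects of $\CP$.

Conversely, let $K\in\CP$ be simple. By Proposition \ref{Prop:holonomic} in the appendix, $\DD K$ is the image of a simple holonomic module. This proves (1), and shows that $\DD$ takes $\CP$ onto $\langle\Pi_P\rangle$.

Both $\DD$ and the duality functor of $\CZ(\CC)$ reverse arrows and products, and both respect the braiding. So $M\mapsto\Phi(\DD^{-1}M)^\vee$ is a braided equivalence $\langle\Pi_P\rangle\simeq\CZ(\CC)$. Together with Theorem \ref{Thm:fusion}, this gives (2). Part (3) follows from the last statement of Proposition \ref{Prop:center}, and from Proposition \ref{Prop:key}(2) with $\Phi(K)=0$.
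\end{proof}

\begin{Exp}
Let $G$ be connected and reductive. A prime is then primitive exactly when it has a central character. So the character D-modules are the simple equivariant modules that are locally finite under the center of $U$. These are the character sheaves in Ginzburg's description \cite{Gi1}.
\end{Exp}

\begin{Exp}
Let $G=\mathbb G_m\ltimes\mathbb G_a$ be the affine group of the line. The zero ideal is primitive, and Proposition \ref{Prop:Mackey} gives $\CC_0=\Vect$. Its packet consists of the delta module at the identity. Lusztig observed in \cite{Lu2} that the $(q-1)$-dimensional character of $G(\mathbb F_q)$ requires two intersection cohomology complexes: the delta sheaf and the constant sheaf on $\mathbb G_a$. In our setting the second lies in $\CM_{\le1}$, and so vanishes in $\CM_2$.
\end{Exp}

\subsection{Completeness}

\begin{proof}[Proof of Theorem \ref{Thm:complete}]
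Let $d$ be minimal such that $L\otimes_U^LX\ne0$ for some finitely generated bimodule $X$ of dimension $d$. Such a bimodule exists, for instance $X=U$. By d\'evissage we may take $X$ critical. Let $P$ be its left annihilator, and put $A=U/P$ and $C=L\otimes^L_UA$. Since $L\otimes_U^LX=C\otimes_A^LX$, we have $C\ne0$. Let $T=H^{-i}(C)$ be its lowest non-zero cohomology.

The functors $\Tor_j^U(L,-)$ kill negligible bimodules, and so factor through $\CB$. Thus the field $\End_\CB(A)$ acts on $T$. Now $T$ has countable dimension over $\C$, while every proper field extension of $\C$ has uncountable dimension. So $P$ is primitive by (F2).

Let $Y$ be finitely generated and negligible. Then $A\otimes_U^L\RHom_{-U}(Y,U)$ has negligible cohomology, and hence $\RHom_{-U}(Y,C)=0$. In degree $-i$ this says $\Hom_{-U}(Y,T)=0$. So $T$ has no negligible sub-bimodule, and contains a critical $Y'\in\CN_P$.

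The pro-object $\DD^{-1}T$ has the simple quotient $S=\DD^{-1}Y'$. The right annihilator of $S$ is the left annihilator of $Y'$, which is linked to $P$. So the left annihilator $P'$ of $S$ is also linked to $P$. Take any $M\in\Pi_P$, with image $\DD K$. Then $KS=\Phi_{P'}(K)S\ne0$ by Lemmas \ref{Lem:linked} and \ref{Lem:exact}(3). By \eqref{eq:dualtensor}, $\Tor_c^U(T,M)$ is not negligible.

All higher $\Tor$ bimodules between $M$ and the cohomology of $C$ are negligible, by Proposition \ref{Prop:duality}. So $H^{-i-c}(C\otimes_U^LM)$ is not negligible. Applying the half-braiding of $M$ to a free resolution of $A$, we get
\be
0\ne L\otimes^L_UA\otimes^L_UM\cong(L*M)\otimes_U^LA.
\ee
Hence $L*M\ne0$.
\end{proof}

\appendix

\section{Holonomicity}\label{app:hol}

In this appendix we lift the simple objects of $\CP$ to simple holonomic D-modules. We need Gabber's equidimensionality theorem \cite[Appendix IV]{Bj}. It concerns a finitely generated module over the enveloping algebra of a finite-dimensional Lie algebra. If all its non-zero submodules have the same dimension, then every irreducible component of its associated variety has that dimension.

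\begin{Prop}\label{Prop:holonomic}
Let $P$ be primitive with $\dim U/P=d$. A simple object of $\CM_d$ that has a non-zero subobject in ${}_P\CN$ is the image of a simple holonomic equivariant D-module.
\end{Prop}

\subsection{A bound on multiplicities}

Represent the given object by $M\in\CM_{\le d}$ with no negligible sub-bimodule. Every non-zero equivariant D-submodule of $M$ has the same image in $\CM_d$. Let $b$ be the least Gelfand--Kirillov dimension, over $D_G$, of a non-zero finitely generated D-submodule. Bernstein's inequality gives $b\ge n$. The sum of the submodules of dimension $b$ is $G$-stable, and we replace $M$ by it. Now every non-zero finitely generated D-submodule has dimension $b$.

The module $M$ contains a non-zero finitely generated sub-bimodule killed by $P$ on the left. Inside it, choose a critical sub-bimodule $Y$ for the group $G^\circ$. The left annihilator $P_0$ of $Y$ is a minimal prime over $P$, hence primitive. By Lemma \ref{Lem:exact}(4) for $G^\circ$, the endomorphism ring of $Y$ modulo negligible bimodules is $\C$.

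Let $Y_0\subset Y$ be a finite-dimensional $G^\circ$-stable generating subspace. Choose a finite-dimensional subspace $W\subset\CO_G$ that contains $1$, generates $\CO_G$, and is stable under left and right translations. We take it large enough to contain the matrix coefficients of $\fg$, and those of $Y_0$ extended by zero. Put $M_k=W^kY\subset M$. These are finitely generated left $U$-modules of dimension $d$.

\begin{Lem}\label{Lem:upper}
We have $\mult(M_k)=O(k^{n-d})$.
\end{Lem}

\begin{proof}
Let $y_1,\dots,y_r$ be a basis of the representation $V_k=U_{\le k}Y_0$. Then $r\ge ak^d$ for a constant $a>0$. Put $\mathbf y=(y_1,\dots,y_r)\in Y^r$.

The sub-bimodule $U\mathbf yU\subset Y^r$ has negligible quotient. Otherwise, by Schur's lemma, there would be a non-zero $(a_j)\in\C^r$ such that $\sum a_jy_j$ generates a negligible sub-bimodule of $Y$. This would force $\sum a_jy_j=0$. Multiplying by $W^k$, we find
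\be\label{eq:density}
\mult\big(W^k(U\mathbf yU)\big)=r\,\mult(M_k).
\ee

The matrix coefficients of $V_k$ lie in $W^{k+1}|_{G^\circ}$. By B\'ezout's theorem, a non-zero function in this space vanishes at the identity to order at most $sk$, for an integer $s$ independent of $k\ge1$. Therefore $U_{\le sk}$ and $U$ have the same image in $\End(V_k)$. By \eqref{eq:leftright}, each $\ad(x)$ acts on $M$ by an operator in $WU=UW$, where $U$ acts on the left. Hence
\be
U\mathbf yU=U\ad(U)\mathbf y=U\ad(U_{\le sk})\mathbf y\subset W^{sk}U\mathbf y.
\ee
So $W^k(U\mathbf yU)$ is contained in $W^{(s+1)k}U\mathbf y$. This is a quotient of the tensor product of $\fg$-modules $W^{(s+1)k}\otimes U/P_0$, whose multiplicity is
\be
\dim_\C W^{(s+1)k}\cdot\mult(U/P_0)=O(k^n).
\ee
Comparing with \eqref{eq:density} proves the lemma.
\end{proof}

\subsection{From multiplicities to dimension}

\begin{Lem}\label{Lem:lower}
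There is $a'>0$ such that $\mult(M_k)\ge a'k^{b-d}$ for all large $k$.
\end{Lem}

\begin{proof}
Let $\fq=\fg\ltimes W$, with $W$ abelian. It acts on the Rees module $\widetilde M=\bigoplus_kM_kt^k$, with $\fg$ acting on the left and $w\in W$ acting by $wt$. This module is generated by $Y_0$.

A non-zero homogeneous vector $mt^k$ generates the submodule $\bigoplus_jW^jUm\,t^{j+k}$. This is a Rees module of the D-module generated by $m$, and so has dimension $b+1$. The largest submodule of $\widetilde M$ of smaller dimension is graded, and therefore zero. By Gabber's theorem, every component of the support of $\gr\widetilde M$ in $\fq^*$ has dimension $b+1$.

We have $\gr\widetilde M=\bigoplus_k\gr M_k$, for good filtrations on the $U$-modules $M_k$. The annihilator of $\gr\widetilde M$ in $S(\fg)$ is that of $\gr M_0$, and defines a variety of dimension $d$. So the support has a component whose coordinate ring $\Lambda=\bigoplus_k\Lambda_k$, graded by the degree in $W$, satisfies $\dim\Lambda_0=d$. As this component is an associated prime, $\Lambda$ embeds in $\gr\widetilde M$ with some shift $k_0$ of the grading.

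The domain $\Lambda\otimes_{\Lambda_0}\Frac\Lambda_0$ is generated in degree one and has Krull dimension $b+1-d\ge1$. Hence the rank of $\Lambda_k$ over $\Lambda_0$ is eventually a polynomial in $k$ of degree $b-d$. This rank is at most $\mult(M_{k+k_0})$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:holonomic}]
Lemmas \ref{Lem:upper} and \ref{Lem:lower} give $b\le n$. So the finitely generated equivariant submodules of $M$ are holonomic, and have finite length. Thus $M$ contains a simple holonomic equivariant submodule, and this has the same image in $\CM_d$ as $M$.
\end{proof}

\end{document}
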